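# Hamiltonian Cycles in Weakly Expanding Digraphs of Constant Degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Li and Methuku constructed connected vertex-transitive digraphs of out-degree two in which every directed cycle misses a twelfth of the vertices. We show that a large constant degree and very weak expansion together remove every obstruction to Hamiltonicity. There is an absolute constant $c>0$ such that, for all large $d$, a $d$-regular digraph is Hamiltonian provided that, in its bipartite double cover, every set $S$ of at most half the vertices is left by at least $d^{1-c}|S|^{1-c}$ edges. The number of vertices may be arbitrarily large compared with $d$. We deduce that every vertex-primitive digraph of sufficiently large degree is Hamiltonian. The same holds for every vertex-transitive digraph of sufficiently large degree on $n$ vertices whose double cover has diameter at most $n^c$.

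## 1. Introduction

The conjectures of Lovász and Thomassen predict that connected vertex-transitive graphs have Hamiltonian paths and, with finitely many exceptions, Hamiltonian cycles. For digraphs, Trotter and Erdős [13] found infinitely many non-Hamiltonian examples. Bucić, Hendrey, Mohar, Steiner and Yepremyan [3] began the quantitative study of the directed problem, and their bounds were improved as follows.

**Theorem 1.1** (Li and Methuku [8]). *Every connected vertex-transitive digraph on $n\ge2$ vertices has a directed cycle of length $\Omega(\sqrt n)$. Infinitely many such digraphs have no directed cycle longer than $11n/12$.*

These examples have out-degree two. It is natural to ask whether Hamiltonicity returns once the degree is a large constant.

In the undirected setting, Ma and Zhao [9] recently found cycles of linear length in all connected vertex-transitive graphs. General results giving spanning cycles have mostly needed degrees that grow with $n$. Bedert, Draganić, Müyesser and Pavez-Signé [1] treat Cayley graphs of degree $n^{1-c}$. The work closest to ours is that of Bradač and Janzer [2]. They treat regular graphs with edge expansion $\gamma$ and degree at least $(\gamma^{-1}\log n)^{C}$ that are bipartite or far from bipartite; see also Müyesser [10]. Draganić, Montgomery, Munhá Correia, Pokrovskiy and Sudakov [4] reach constant degree, but they require strong expansion and use Pósa rotations, which are unavailable in digraphs.

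The *double cover* $B(D)$ of a digraph $D$ has a *tail* $v^+$ and a *head* $v^-$ for each vertex $v$, and an edge $u^+v^-$ for each arc $uv$. Its perfect matchings are the cycle factors of $D$. Our main result allows directions, constant degree and sublinear expansion at the same time.

**Theorem 1.2.** *There are $c>0$ and $d_0$ with the following property. Let $D$ be a $d$-regular digraph on $n$ vertices, with $d\ge d_0$. Suppose that every set $S$ of at most $n$ vertices of $B(D)$ is left by at least $d^{1-c}|S|^{1-c}$ edges. Then $D$ has a directed Hamiltonian cycle.*

The hypothesis holds, for example, if the second singular value of $D$ is at most $d-2d^{1-c}$. It is far weaker than a spectral gap, since a bisection may cut only an $n^{-c}$ fraction of the edges. There is also a bipartite version.

**Theorem 1.3.** *There are $c>0$ and $d_0$ such that a $d$-regular bipartite graph with $d\ge d_0$ is Hamiltonian whenever every set $S$ of at most half its vertices is left by at least $d^{1-c}|S|^{1-c}$ edges.*

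In symmetric digraphs, a bound on the diameter can replace expansion. A digraph is *vertex-primitive* if its automorphism group is transitive and preserves no nontrivial partition of the vertices.

**Theorem 1.4.** *There are $c>0$ and $d_0$ such that a vertex-transitive digraph $D$ on $n$ vertices, of out-degree at least $d_0$, is Hamiltonian in each of the following cases:*

1. *$B(D)$ is connected and has diameter at most $n^c$;*
2. *$D$ is vertex-primitive.*

We do not settle whether *every* connected vertex-transitive digraph of large degree is Hamiltonian. Our proof needs the double cover to expand, and this fails for some of these digraphs.

### 1.1. Structure of the paper

Section 2 outlines the argument. Sections 3 and 4 develop sampling results whose hypotheses do not involve the number of vertices. Section 5 uses them to find disjoint paths. Section 6 builds a hierarchy of absorbers and proves Theorems 1.2 and 1.3. Section 7 proves Theorem 1.4.

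### 1.2. Notation

The digraphs in our theorems are finite and have no loops or parallel arcs. A *network* is a connected graph with positive edge weights $x$. The *degree* $\pi(v)$ is the total weight at $v$. For a real function $f$ on the vertices, put
$$\|f\|=\|f\|_x=\sum_{uv}x(uv)|f(u)-f(v)|,\qquad \mathcal E(f)=\sum_{uv}x(uv)(f(u)-f(v))^2 .$$
We fix small constants $1\gg\delta\gg a>0$, chosen in this order, and put $r=1/(1-a)$. A network is *$\kappa$-expanding* if
$$\min_{b\in\mathbb R}\|f-b\|_{L^r(\pi)}\le \|f\|/\kappa\quad\text{for all }f.$$
By the coarea formula, this holds if $x(\partial S)\ge\kappa\,\pi(S)^{1-a}$ for every set $S$ carrying at most half of $\pi$.

A *bond* is a cut with both sides connected. Every cut is a disjoint union of consistently oriented bonds.

We use the following form of the max-flow min-cut theorem. If $|\sum_v\psi(v)f(v)|\le\varepsilon\|f\|_x$ for all $f$, then $\psi$ is the divergence of a flow bounded by $\varepsilon x$ on every edge. In a bipartite network $z$, write $\nabla f(uw)=f(u)-f(w)$, where $u$ is the tail. Then the degrees of $z$ can be changed to prescribed values $\pi$, multiplying each weight by a factor in $[1/2,3/2]$, provided that
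$$\Big|\sum_{\text{tails}}\pi f-\sum_{\text{heads}}\pi f-\sum z\,\nabla f\Big|\le\tfrac12\|f\|_z\quad\text{for all }f.\tag{1}$$

Constants in $O(\cdot)$, $\Omega(\cdot)$ and $\Theta(\cdot)$ do not depend on $\delta$ or $a$. We omit rounding when it plays no role.

## 2. Proof Overview

### 2.1. Proof sketch for Theorem 1.2

We merge the cycles of a cycle factor by switching along alternating cycles of $B(D)$. These alternating cycles may all be long, so a switch that absorbs one cycle can create many others.

To prevent this, we plant directed paths, called *strings*, that pass through $t$ layers in order. Each layer has special arcs, called *taps*, that lie off the strings. Any set of its taps can be switched along alternating cycles whose other old arcs lie on strings, in that same layer. After such switches, every affected trajectory still moves through the layers in order and reaches the end of a string. Thus any family of cycles containing taps can be absorbed without creating a cycle that avoids the ends of the strings.

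There are far fewer strings than taps. We attach the end of each string to a tap of a sparser structure of the same kind, and repeat. At the last level there is a single string.

The sparser levels have density far below $1/d$, so they cannot be induced subdigraphs. We build them as minors, alternately sampling vertices and contracting paths to restore the degree. The sampling must preserve all cuts at constant degree. We achieve this with the local lemma and a bound on the number of bonds.

The scheme is in the spirit of iterative absorption [7]. The switch used at the last level is a standard absorbing gadget.

### 2.2. Proof sketch for Theorem 1.4

A theorem of Tessera and Tointon turns the diameter bound into fast growth of balls. We give a little extra weight to edges used by random geodesics, and obtain the weighted form of the hypothesis of Theorem 1.2.

## 3. Sampling in Weakly Expanding Networks

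In Sections 3–5, $t$ is large in terms of $a$, and
$$\lambda=t^\delta,\qquad \eta=\lambda^{-30},\qquad \lambda^{10^5}\le\Delta\le t^{O(1)}.$$
Except in Lemma 3.2, the networks in our statements are $\lambda^{-1}$-expanding, have degrees between $1/2$ and $t^{O(1)}$, and have weights at least $e^{-O(\lambda)}$.

Each construction below loses a factor of at most $t^{O(a)}$ in expansion. We always start from $\lambda^{-1/2}$-expanding networks and apply $O(\log(1/\delta))$ constructions in succession. Hence these assumptions remain valid.

### 3.1. Resistance and mixing

The following are the usual Sobolev and Nash estimates.

**Lemma 3.1.**

1. *If $b$ is a $\pi$-median of $f$, then $\|f-b\|_{L^{2/(1-2a)}(\pi)}=O(\lambda)\mathcal E(f)^{1/2}$. In particular, all effective resistances are $O(\lambda^2)$. Also, $|\mu(f)-b|=O(\lambda\Delta^{-1/3})\mathcal E(f)^{1/2}$ for every probability measure $\mu$ with atoms $O(1/\Delta)$.*
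2. *Consider a product of doubly stochastic matrices, $j$ of which are $\lambda^{-1}$-expanding as bipartite networks. Each row of the product is within $(\lambda^3/j)^{1/(4a)}$ of uniform in $\ell^2$.*

*Proof.* For (1), assume $b=0$. Apply expansion to $\operatorname{sgn}(f)|f|^{(2-2a)/(1-2a)}$ and use Cauchy–Schwarz. Replacing the optimal constant by a median costs only a constant factor. The two consequences follow from Hölder's inequality.

For (2), let $f$ be the current row minus the uniform vector, and let $g$ be its image under the next factor. Always $\|g\|_2\le\|f\|_2$ and $\|f\|_1\le2$. The function equal to $f$ on the tails and $g$ on the heads has energy $\|f\|_2^2-\|g\|_2^2$. For an expanding factor, (1) and Hölder's inequality show that this is $\Omega(\lambda^{-2})\|f\|_2^{2+4a}$. Iterating gives the claim. ∎

### 3.2. Networks of small resistance have few bonds

Karger's bound on the number of cuts [6] depends on the number of vertices. Easo, Severo and Tassion [5] obtained an exponential bound on the number of minimal cutsets in uniformly transient graphs. We need a weighted finite version whose exponent tends to zero with the resistance.

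**Lemma 3.2.** *Suppose that a network has effective resistances at most $R$ and weights at least $\theta$. For an absolute constant $C$ and every edge $e$,*
$$\sum_{\text{bonds }F\ni e}\exp\big(-CR\,x(F)\log(2+1/(R\theta))\big)\le1 .$$

*Proof.* Rescale so that $R=1/100$, and assume $\theta\le1$. Let $L$ be the Laplacian, and let $\tau$ denote the weighted number of spanning trees. Let $S$ be a side of a bond of weight $k$. We claim that
$$\det L[S]\le\tau(S)\exp\big(O(k\log(2/\theta))\big).\tag{2}$$

Write $L[S]=L_S+J$, where $L_S$ is the Laplacian of the network induced on $S$. The diagonal matrix $J$ has trace $k$, and we regard it as a measure on $S$. For $0<z\le1$, put $N(z)=z\operatorname{tr}(J(L_S+zJ)^{-1})$. Since $\det(L_S+zJ)\sim zk\tau(S)$ as $z\to0$,
$$\det L[S]=k\,\tau(S)\exp\int_0^1(N(z)-1)\,\frac{dz}z .$$
The diagonal entries of $L[S]^{-1}$ are resistances to $S^c$, so $N(z)\le N(1)\le k$.

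Splitting off the constant functions gives $N(z)-1\le zkM^2$. Here $M$ is the largest value attained by a function $f$ on $S$ with
$$\sum Jf=0,\qquad \mathcal E_S(f)+z\sum Jf^2\le1.$$
Fix such an $f$ attaining $M$; we may assume $M>0$. Divide $(M/2,M)$ into $j=\lceil8/(zM^2)\rceil$ equal open intervals. At least half of them have preimages of $J$-measure at most $1$.

Truncate $f$ to one of these intervals and rescale, obtaining a function $g$ with minimum $0$ and maximum $1$. If $g$ takes no value in $(1/3,2/3)$, then $\mathcal E_S(g)\ge\theta/9$ because $S$ is connected. Otherwise, extend $\min(g,1-g)$ by zero outside $S$. The resistance bound gives $100/9\le\mathcal E_S(g)+1/4$, so again $\mathcal E_S(g)\ge\theta/9$.

Summing over the intervals gives $1\ge\theta M^2/(72j)$, whence $M^2=O(1/(\theta\sqrt z))$. Therefore $N(z)-1\le k\min\{1,O(\sqrt z/\theta)\}$, and integration proves (2).

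Now let $e=uv$, with $u\in S$ and $v\notin S$. By the matrix-tree theorem and Fischer's inequality,
$$\tau\le\det L[S]\,\det L[S^c\setminus v]\le\det L[S]\,\det L[S^c],$$
where the last step uses $(L[S^c]^{-1})_{vv}\le1$. Kirchhoff's formula gives $\sum_S\tau(S)\tau(S^c)\le R\tau$. Applying (2) to both sides of each bond completes the proof. ∎

Consider events determined by independent variables. Call a family of events *admissible* if its members have weights $w(E)\le e^{-\lambda^2}$ such that:

- $\Pr(E)\le w(E)^3$;
- $E$ depends on at most $e^{O(\lambda)}\log(1/w(E))$ variables;
- the events depending on any one variable have total weight at most $e^{O(\lambda)}$.

The local lemma, applied with the numbers $w(E)^2$, shows that an admissible family can be avoided. A union of $e^{O(\lambda)}$ admissible families is admissible.

In particular, a family is admissible if each event has probability at most $e^{-3\lambda^2}$ and involves $e^{O(\lambda)}$ variables, and each variable occurs in $e^{O(\lambda)}$ events. We call these *local events*. All the estimates for single neighbourhoods and single measures below are of this kind, by the Chernoff or bounded differences inequality.

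### 3.3. Sampling edges

**Lemma 3.3** (Sparsification). *Let $x$ be a bipartite network with weights at most $1/q$, where $q\ge\lambda^{20}$. Keep each edge $e$ independently with probability $qx(e)$. Outside an admissible family, the kept edges carry a network $z$ with the same degrees as $x$, weights $\Theta(1/q)$, and $\|f\|_z=\Theta(\|f\|_x)$ for all $f$.*

*Proof.* Give each kept edge weight $1/q$. For a bond of weight $k$, consider separately the edges whose tails lie on each side. Require each of the two totals to be preserved up to $k/100$. This fails with probability $e^{-\Omega(qk)}$, and $k=\Omega(1/\lambda)$. By Lemmas 3.1 and 3.2, these events are admissible with weights $e^{-\lambda^4k}$.

The estimates extend from bonds to cuts by addition, and to functions by the coarea formula. Finally, (1) restores the degrees. ∎

If the weights are at most $1/(q+q')$, we can obtain sparsifications with parameters $q$ and $q'$ and disjoint supports. It suffices to make the two selections of each edge mutually exclusive.

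### 3.4. Sampling local averages

Vertex sampling is harder. One vertex can contribute a constant to a cut, so the failure probability does not beat the number of bonds. We overcome this by recording a cut only on a sparse set of landmarks.

For a probability measure $\mu$, put $\operatorname{osc}(\mu,f)=\sum_{v,v'}\mu(v)\mu(v')|f(v)-f(v')|$.

**Lemma 3.4.** *Let $\Gamma$ be a network with degrees $O(1)$ and weights $O(1/\Delta)$. Consider a family of* probes *$u$, each with a mass $m_u\le1$ and a probability measure $\mu_u$ on $V(\Gamma)$ with atoms $O(1/\Delta)$. Assume that positive masses and atoms are at least $e^{-O(\lambda)}$, and that*
$$\sum_um_u\mu_u(v)=O(1),\qquad \sum_um_u\operatorname{osc}(\mu_u,f)=O(\|f\|)$$
*for all $v$ and $f$. Let $\theta_u(v,v')\in[-1,1]$ be functions of independent variables, satisfying one of the following conditions.*

*(A) Each $\theta_u(v,v')$ has mean zero. Each array $\theta_u$ depends on at most $\Delta^{1/10}$ variables, and each variable affects probes of total mass at most $\Delta^{1/10}$.*

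*(B) Each probe and each vertex is assigned a variable. A variable belongs to at most one probe and at most two vertices, and $u$ does not share its variable with a vertex in the support of $\mu_u$. The function $\theta_u(v,v')$ depends only on the variables of $u,v,v'$, and has mean zero in the variable of $u$.*

*Then, outside an admissible family, every $f$ satisfies*
$$\Big|\sum_um_u\sum_{v,v'}\mu_u(v)\mu_u(v')\,\theta_u(v,v')\,(f(v)-f(v'))_+\Big|=O(\Delta^{-1/20})\|f\|.$$

*Proof.* Call the sum $\Phi(f)$ and put $\rho=\Delta^{-1/2}$. Let $P_y$ be the one-step distribution of the random walk on $\Gamma$ from $y$. Choose $e^\lambda$ independent $\rho$-random vertex sets $\Lambda$. Avoiding local events, we fix them so that the following hold.

- Every $\mu_u(\Lambda)$ and $P_y(\Lambda)$ lies in $[\rho/2,2\rho]$.
- Two distinct vertices that are within distance three, or in the support of a common probe, lie together in at most a $2\rho^2$ fraction of the sets.
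- For distinct $v,v'$ in the support of $\mu_u$, the fraction $\sigma(u,v,v')$ of sets that *accept* $(u,v,v')$ is at least $\rho^2/2$.

Here a set accepts $(u,v,v')$ if it contains $v$ and $v'$ and, in case (B), no vertex sharing the variable of $u$.

Define $\Phi_\Lambda$ by keeping only the terms accepted by $\Lambda$ and dividing each by its $\sigma$. Then $\Phi$ is the average of the $\Phi_\Lambda$.

Use a superscript $\Lambda$ for conditioning on $\Lambda$. Build a network on $\Lambda$ as follows. For each edge $yy'$ of $\Gamma$, add weight $\Gamma(yy')P^\Lambda_y(v)P^\Lambda_{y'}(v')$ to $vv'$. For each probe $u$, add weight $m_u\mu_u^\Lambda(v)\mu_u^\Lambda(v')$. By the second property, the average of $\|f\|_\Lambda$ is $O(\|f\|)$.

This network has resistances $O(\rho)$. Indeed, given $g$ on $\Lambda$, the function $G(y)=P_y^\Lambda(g)$ satisfies $\mathcal E_\Gamma(G)\le\mathcal E_\Lambda(g)$. For $v\in\Lambda$, Jensen's inequality gives
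$$\sum_{y,y'}\Gamma(yy')P_y^\Lambda(v)\,(g(v)-G(y'))^2\le2\mathcal E_\Lambda(g).$$
The coefficients sum to $\Theta(1/\rho)$, and the distribution they induce on $y'$ has atoms $O(1/\Delta)$. By Lemma 3.1, $g(v)$ is therefore within $O(\sqrt\rho+\lambda\Delta^{-1/3})\mathcal E_\Lambda(g)^{1/2}$ of a median of $G$.

Let $S$ be a side of a bond of weight $k$ in this network, so $k=\Omega(\Delta^{1/2})$. Probe $u$ contributes $O(m_u\operatorname{osc}(\mu_u^\Lambda,1_S))$ to $\Phi_\Lambda(1_S)$, and these bounds sum to $O(k)$. Hence
$$\Pr\big(|\Phi_\Lambda(1_S)|>\Delta^{-1/20}k\big)\le2\exp(-\Omega(\Delta^{-3/10}k)).$$
In case (A) this is the bounded differences inequality. In case (B), condition on the variables of $\Lambda$ and use Hoeffding's inequality.

By Lemma 3.2, these events are admissible with weights $\exp(-\Delta^{-2/5}k)$. If none occurs, then $|\Phi_\Lambda(f)|\le\Delta^{-1/20}\|f\|_\Lambda$ for all $f$, by decomposition into bonds and the coarea formula. Now average over $\Lambda$. ∎

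## 4. Splitting a Matrix into Exactly Balanced Classes

### 4.1. Systems and thin sets

A *system* is a doubly stochastic matrix $x$ with zero diagonal, indexed by a set of *nodes*. Its positive entries are its *arcs*. It gives the edge $u^+v^-$ the weight $x(u,v)$. We use two kinds of system.

- A *one-sided* system has one *side*, consisting of all nodes and regarded as opposite to itself. It has one *block*, the whole double cover.
- A *two-sided* system has two sides, and every arc joins opposite sides. It has two blocks, one for each direction.

The blocks are networks. A system is $\kappa$-expanding if its blocks are, and has *spread* $\Delta$ if its entries are at most $1/\Delta$. In this section, $x$ has spread $\Delta$ and sides of size $n$, and $\varepsilon=\Delta^{-1/30}$.

For a vertex $y$ of a block, let $\mu_y$ be its one-step distribution. Put $\bar f(y)=\mu_y(f)$ and $\operatorname{osc}_yf=\operatorname{osc}(\mu_y,f)$. Note that $\|\bar f\|\le3\|f\|$.

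Fix a side $U$. Let $f$ be a function on the block containing $U^+$, and $g$ a function on the block containing $U^-$. These are unrelated functions even if the two blocks coincide. Define
$$\operatorname{gap}_u(f,g)=\sum_{v,v'}\mu_{u^+}(v)\mu_{u^-}(v')|f(v)-g(v')|,\qquad \|f,g\|=\|f\|+\|g\|+\sum_{u\in U}\operatorname{gap}_u(f,g).$$
This is the seminorm of a network on disjoint copies of the two blocks. That network expands as well as the blocks do, up to a constant factor. To see this, apply Hölder's inequality to
$$n|b-b'|\le\sum_u\operatorname{gap}_u(f,g)+\|f-b\|_1+\|g-b'\|_1 .$$

A function $\gamma\ge0$ on $U$ is *$\beta$-thin* if, for both signs and all $v,f,g$,
$$\sum_u\gamma(u)\mu_{u^\pm}(v)\le\beta,\qquad \sum_u\gamma(u)\operatorname{osc}_{u^\pm}f\le\beta\|f\|,\qquad \sum_u\gamma(u)\operatorname{gap}_u(f,g)\le\beta\|f,g\|.\tag{3}$$
A set is thin if its indicator is. The constant function $1$ is $O(1)$-thin.

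For an edge $uw$ of a block, put
$$d_{uw}(f)=\sum_{v,v'}\mu_u(v)\mu_w(v')|f(v)-f(v')|\ \ge\ |\nabla\bar f(uw)|.$$
The triangle inequality through $f(w)$, with the first two conditions in (3), gives
$$\sum_{u,w}x(uw)\gamma(u)d_{uw}(f)\le2\beta\|f\|.\tag{4}$$
The same holds with tails and heads exchanged.

Lemma 3.4(A), together with local events, gives the following two facts. Each holds outside an admissible family.

**(S1)** Let $\gamma$ be a random function with $|\gamma|\le\Delta^{1/100}$. Suppose that each value depends on at most $\Delta^{1/10}$ variables, and each variable affects at most $\Delta^{1/10}$ values. Replacing $\gamma$ by $\mathbb E\gamma$ changes the three sums in (3) by at most $\varepsilon$, $\varepsilon\|f\|$ and $\varepsilon\|f,g\|$, respectively. The last bound also holds with $\bar f(u^+)-\bar g(u^-)$ in place of $\operatorname{gap}_u(f,g)$.

**(S2)** Colour the nodes independently. Let $\phi(uw)$ depend only on the colours of the two ends of the edge $uw$, with $|\phi|\le\Delta^{1/100}$. Replacing $\phi$ by $\mathbb E\phi$ changes each of $\sum x\phi\,d_{uw}(f)$ and $\sum x\phi\,\nabla\bar f$ by at most $\varepsilon\|f\|$.

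For (S1), use the probes $\mu_{u^+}$, $\mu_{u^-}$ and $(\mu_{u^+}+\mu_{u^-})/2$. For (S2), each edge $uw$ is a probe of mass $x(uw)$ and measure $(\mu_u+\mu_w)/2$.

### 4.2. Random classes inherit expansion

**Lemma 4.1.** *Let $E$ satisfy the first two conditions of (3) on each side, with parameter $\eta$. Loops of $x$ are permitted on $E$. Colour the nodes outside $E$ independently. Let $P,Q$ be colour classes on opposite sides, with probabilities $p,q\ge\Delta^{-1/500}$. Put $\alpha=1_P/p$ on tails, $\beta=1_Q/q$ on heads, and $z=x\alpha\beta$.*

*Outside an admissible family, for every $f$ on $P^+\cup Q^-$ there is a function $h$ on the block with*
$$\|h\|+\sum(\alpha+\beta)|f-\bar h|=O(\|f\|_z).\tag{5}$$

*Proof.* By (S1), all neighbourhood averages of $\alpha$ and $\beta$ are $1+O(\eta)$.

For every tail $u$, let $h(u)$ be the average of $f$ with weights $x(uw)\beta(w)$. For every head $w$, let $h(w)=\sum_ux(uw)h(u)$. Put
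$$T=\sum_{u,w}x(uw)\beta(w)|h(u)-f(w)|.$$
Then $\sum\beta|f-\bar h|\le T$ and $\sum_w\beta(w)\operatorname{osc}_wh\le2T$. Since $\|h\|\le\sum_w\operatorname{osc}_wh$, fact (S1) and the thinness of $E$ give $\|h\|=O(T)$.

By (4) and (S2),
$$\sum_{u,w}x(uw)\gamma(u)\beta(w)|\bar h(u)-f(w)|=\begin{cases}O(T)&\text{if }\gamma=\alpha,\\ O(\eta T)&\text{if }\gamma=1_E.\end{cases}\tag{6}$$
Put
$$o_u=\sum_{w,w'}x(uw)x(uw')\beta(w)\beta(w')|f(w)-f(w')|.$$
We have $\sum_uo_u\ge T/2$, while (6) gives $\sum_{u\in E}o_u=O(\eta T)$.

Let $g$ equal $f$ on $Q^-$ and $h$ elsewhere. Then $\|g\|=O(T)$. Lemma 3.4(B), evaluated at $g$, gives
$$\sum_u\alpha(u)o_u\ge\sum_{u\notin E}o_u-\varepsilon\|g\|\ge T/4 .$$
The left side is $O(\|f\|_z)$, so $T=O(\|f\|_z)$. The first case of (6) now bounds $\sum\alpha|f-\bar h|$, which proves (5). ∎

Inequality (5) transfers expansion to $z$. Indeed, the positive values of $\alpha$ and $\beta$ are at least $1$, so Jensen's inequality gives
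$$\|f-b\|_{L^r(\alpha+\beta)}\le\sum(\alpha+\beta)|f-\bar h|+O(\|h-b\|_r).\tag{7}$$
Multiplying all weights of a network by $p$ multiplies its expansion by $p^a$.

### 4.3. Making the classes exactly balanced

Random classes need not have a perfect matching between them. We correct each class using a small pool of extra nodes.

**Lemma 4.2** (Classes). *Let $p_i\ge\Delta^{-1/1000}$ have sum at most $1/2$, with each $p_in$ an integer. Assign a side to each index $i$. Let $E_i$ be disjoint, possibly empty, sets in these sides, with $E_i$ being $\eta^2p_i$-thin.*

*Then there are disjoint $O(p_i)$-thin* classes *$A_i\supseteq E_i$ of size $p_in$ in these sides. Whenever $A_i$ and $A_j$ lie on opposite sides, there is a network on $A_i^+\cup A_j^-$, called their* link, *with the following properties.*

1. *The degrees are constant on each class, and equal $1$ on the larger class.*
2. *Each positive weight is $\Theta(x(u,v)/\min(p_i,p_j))$.*
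3. *Expansion decreases by a factor of at most $t^{O(a)}$.*
4. *$\|\bar f\|_{\rm link}=O(\max(p_i,p_j))\|f\|$ for all $f$.*

*Moreover, $C_i\subseteq A_i\subseteq C_i\cup Z_i\cup E_i$, where $C_i$ and $Z_i$ are classes of an independent colouring, with probabilities $(1-\eta)p_i$ and $2\eta p_i$. This colouring is only required to avoid an admissible family.*

*Proof.* Colour the nodes outside $E=\bigcup E_i$. In addition to $C_i$ and $Z_i$, use a colour $Z_i'$ of probability $2\eta p_i$ on the opposite side. Assume the conclusions of (S1), (S2) and Lemma 4.1 for the functions used below.

**Step 1: choosing $A_i$.** Drop the index from $p_i,C_i,Z_i,Z_i',A_i$. We find $A$ such that, for both signs and all $h$,
$$\Big|\sum_u(1_A(u)-p)\,\bar h(u^\pm)\Big|\le\lambda^{-5}p\,\|h\|,\tag{8}$$
where the sum is over the side of $A$.

Put $\psi=p-1_C-1_{E_i}-\frac121_Z$. Its mean is $p1_E-1_{E_i}$, whose absolute value is $O(\eta^2p)$-thin. Write $F(u)=\bar f(u^+)-\bar g(u^-)$. By (S1),
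$$\Big|\sum\psi F\Big|=O(\eta^2p)\|f,g\|,\qquad \sum_Z|F|\ge\eta p\,\|f,g\|-O(\eta p)(\|f\|+\|g\|).$$
The second estimate uses $\operatorname{gap}_u(f,g)\le|F(u)|+\operatorname{osc}_{u^+}f+\operatorname{osc}_{u^-}g$. It follows that
$$\Big|\sum\psi F\Big|\le\tfrac12\sum_Z|F|+O(\eta p)(\|f\|+\|g\|).$$
By the Hahn–Banach theorem, there is $y:Z\to[-1/2,1/2]$ with
$$\Big|\sum(\psi-y)F\Big|=O(\eta p)(\|f\|+\|g\|)\quad\text{for all }f,g.\tag{9}$$
Taking $f=1$ and $g=0$ shows that $\sum_Z(y+\frac12)$ is the integer $pn-|C|-|E_i|$.

We now round $y+\frac12$. By (5) and (7), the network $x/(2\eta p)$ on $Z^+\cup Z'^-$ is expanding. Sparsify it with $q=\lambda^{20}$ and take a spanning tree $\mathcal T^+$ of the result. By (S2),
$$\sum_{e\in\mathcal T^+}|\nabla\bar h(e)|=O(\lambda^{20}\eta p)\|h\|.$$
Construct $\mathcal T^-$ on $Z'^+\cup Z^-$ in the same way.

Root both trees. Their descendant sets induce two laminar families on $Z$. The incidence matrix of a union of two laminar families is totally unimodular. Hence there is $Y\subseteq Z$ such that $1_Y-y-\frac12$ has total sum zero, and has sum at most $1$ in absolute value on every member of either family. Summation by parts on the trees gives
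$$\Big|\sum_{u\in Z}\big(1_Y(u)-y(u)-\tfrac12\big)\bar h(u^\pm)\Big|=O(\lambda^{20}\eta p)\|h\|.$$
Together with (9), this proves (8) for $A=C\cup E_i\cup Y$. This set has size $pn$, and it is $O(p)$-thin by (S1).

**Step 2: constructing the links.** Put $\alpha=1_{A_i}/p_i$ on tails and $\beta=1_{A_j}/p_j$ on heads. Let $z=x\alpha\beta$, except that $z(uw)=0$ when both $u\notin C_i$ and $w\notin C_j$. The degrees of $z$ are $(1+O(\eta))\alpha$ and $(1+O(\eta))\beta$.

The function $1_{Z_i\cup E_i}/p_i$ has an $O(\eta)$-thin mean, and likewise for $j$. Thus (4) and (S2) give
$$\sum z\,d_{uw}(h)=O(\|h\|),\qquad \sum z\,\nabla\bar h=\sum x\,\nabla\bar h+O(\eta)\|h\|.\tag{10}$$

Given $f$, apply Lemma 4.1 to its restriction to $C_i^+\cup C_j^-$. Every other vertex sends all its $z$-weight into this set. By the triangle inequality and (10), inequality (5) therefore holds for the present $\alpha,\beta,z$. So does (7).

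We check (1) with target degrees $\alpha$ and $\beta$, writing $f=(f-\bar h)+\bar h$. The first part contributes $O(\eta)\|f\|_z$, by (5) and the degree estimate. By (8) and (10), the second part contributes
$$\sum_{\text{tails}}\bar h-\sum_{\text{heads}}\bar h-\sum x\,\nabla\bar h+O(\lambda^{-5})\|h\|=O(\lambda^{-5})\|f\|_z .$$
Here the first three terms cancel because $x$ is doubly stochastic. Hence the degrees can be made exactly $\alpha$ and $\beta$. Multiplying the weights by $\max(p_i,p_j)$ gives the link. ∎

Two distinct classes of equal size on opposite sides, with their two links, form a two-sided system. We call it a *subsystem*.

## 5. Disjoint Paths and Minors

In this section all systems are two-sided.

A digraph $H'$ is a *minor* of $H$ if $V(H')\subseteq V(H)$ and each arc $uv$ of $H'$ is represented by a directed $u$–$v$ path in $H$ (a cycle if $u=v$), subject to two conditions:

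- the paths have no internal nodes in $V(H')$;
- the paths of two arcs with different tails and different heads are internally disjoint.

A minor of a minor is a minor. We apply this terminology to a system through its arcs.

### 5.1. Routing through a medium

A *medium* for classes $A,B$ is a pair of further classes, one on each side, of size $\lambda^{20}\max(|A|,|B|)$. The links define a random walk that enters the medium from $A$, alternates between its two classes, and then leaves to $B$. Every step takes the uniform distribution to the uniform distribution. We choose the parity of the number of steps as required. The links may first be sparsified.

**Lemma 5.1.** *Let $|B|=m|A|$. Consider a symmetric relation on $A\times B$ in which each pair is related to at most $R$ pairs, where*
$$mR\le\lambda^{-11}\min\{|B|,\lambda^{1/(5a)}\}.$$
*Then there are internally disjoint paths from $A$ to $B$ through the medium such that $m$ start at each node of $A$, one ends at each node of $B$, and no two have related pairs of ends. The same holds with all directions reversed.*

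*Proof.* Replace each node of $A$ by $m$ copies. Use walks with $\lambda^4$ or $\lambda^4+1$ steps in the medium. Their transition matrix $Q$ is doubly stochastic.

By Lemma 3.1(2), the entries of $Q$ are at most $1/|B|+\lambda^{20-1/(4a)}$. The same lemma shows that the entries of $(QQ^{\mathsf T})^j$ differ from $1/|B|$ by at most $\lambda^{20}(j\lambda)^{-1/(4a)}$. Summing over $j$ shows that the bipartite network $Q$ has resistances $O(1)$. Its weights are at least $e^{-O(\lambda^5)}$.

Select each possible walk $\omega$ independently with probability $p_\omega$, equal to $\lambda^{10}$ times its probability as a random walk from its start. Two walks *conflict* if they meet in the medium or have related pairs of ends. For each $\omega$, the sum of $p_{\omega'}$ over the walks conflicting with it is at most
$$\lambda^{10}\big(O(\lambda^8)\lambda^{-20}+mR\max Q\big)=O(1/\lambda).$$

There are two types of bad event. The first is that two conflicting walks are selected. The second concerns a bond of $Q$ of weight $k$, with a side $S$ such that the edges from tails in $S$ to heads outside $S$ have weight at least $k/2$. The event is that no walk is selected for any of these edges. Its probability is at most $e^{-\lambda^{10}k/2}$.

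Events of the first type are increasing, and those of the second type are decreasing. By Harris's inequality, the lopsided local lemma applies with adjacency only between events of different types that share a variable. Give the events the weights $4p_\omega p_{\omega'}$ and $e^{-\lambda^{10}k/4}$, respectively. By Lemma 3.2, the neighbours of a conflict event have total weight $o(1)$. The neighbours of a bond event have total weight $O(\lambda^9k)$. So all bad events can be avoided.

Suppose that the selected walks violate Hall's condition at a set $X$ of tails, and put $S=X\cup N(X)$. Since $Q$ is doubly stochastic, more than half the weight of $\partial S$ has its tail in $S$. The same is then true of one of the bonds of $\partial S$, so a bad event occurs. This contradiction shows that there is a perfect matching of selected walks. Erasing their loops gives the paths. ∎

**Lemma 5.2.** *Suppose that a class $A$ has a medium whose classes have size at most $\lambda^{1/(5a)}$. Then any ordered pairs in $A$ with distinct first entries and distinct second entries can be joined by internally disjoint paths through the medium. Pairs $(u,u)$ are allowed and give cycles.*

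*Proof.* For each pair, independently choose a walk with $2\lambda^4$ steps in the medium, conditioned on its ends. After $\lambda^4$ steps, every distribution is within a factor of two of uniform. Apply this to the longer of the two parts of a walk before and after a given time. It shows that the expected number of walks at a given node at that time is $O(\lambda^{-20})$.

Take as a bad event each choice of two specific intersecting walks. The bad events involving any one of our pairs have total probability $O(\lambda^{-12})$, so the local lemma applies. Finally, erase loops inside the medium. ∎

### 5.2. Contracting paths increases the spread

**Lemma 5.3** (Boosting). *Let $A,A'$ be classes of equal density $p\le\lambda^{-100}$ on opposite sides. Suppose that each node has at most $q$ neighbours, and that $(q/p)^2\le\lambda^{-40}\min\{n,\lambda^{1/(5a)}\}$. Using $O(1)$ auxiliary classes of densities $\lambda^{-22}$ and $\lambda^{-2}$, one can construct a system with sides $A,A'$ that is a minor of $x$. Each of its positive entries is $\Theta(\lambda^{44}p)$ times an entry of $x$. Expansion decreases by a factor of at most $t^{O(a)}$.*

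*Proof.* We construct the block from $A$ to $A'$. The other block uses different auxiliary classes. Take classes $B,B'$ of size $m|A|$ on opposite sides, where $m=\lambda^{-22}/p$, and take two media.

First use Lemma 5.1 to find paths from $B'$ to $A'$. Require that two nodes with a common in-neighbour are sent to different nodes of $A'$.

Then find paths from $A$ to $B$. Require that two nodes reached from the same node of $A$ have no common out-neighbour, and have no out-neighbours in $B'$ sent to the same node of $A'$. In both applications $R=O(mq^2)$.

Each arc of the link from $B$ to $B'$ now extends to a path from $A$ to $A'$. No two of these paths have the same pair of ends. Give each the weight of its link arc divided by $m$. The result is doubly stochastic and is a minor. Lifting functions from $A\cup A'$ to $B\cup B'$ shows that this contraction loses a factor of at most $m^a$ in expansion. ∎

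### 5.3. Choosing the taps

**Lemma 5.4.** *Let $\zeta>0$ be a small absolute constant, and let $Z$ be a $\zeta$-random subset of a side $U$. Outside an admissible family, for every $Y\subseteq Z$ there are disjoint directed cycles that cover $Y$ and avoid $Z\setminus Y$.*

*Proof.* By (S1), $Z$ is $O(\zeta)$-thin. Given a function $f$ on the other side, extend it to each block by taking neighbourhood averages at the copies of $U$. Both oscillations at $u$ are at most $2\operatorname{gap}_u$. The third condition in (3) therefore gives
$$\sum_{u\in Z}\operatorname{gap}_u\le\tfrac14\sum_{u\in U\setminus Z}\operatorname{gap}_u\le\tfrac14\sum_{u,v\notin Z}x(u,v)|f(u)-f(v)|,$$
for any choice of the values of $f$ on $U\setminus Z$.

Start from the circulation $x/2$. Double it on the arcs at $Y$, and delete it on the arcs at $Z\setminus Y$. By the displayed inequality, the resulting imbalance can be corrected by changing the flow on each arc avoiding $Z$ by at most $x/8$.

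We obtain a circulation with throughput $1$ on $Y$, $0$ on $Z\setminus Y$, and at most $1$ elsewhere. Integrality of circulations gives the cycles. ∎

## 6. A Hierarchy of Absorbers

We prove the following weighted form of Theorem 1.2.

**Theorem 6.1.** *Let $\Delta$ be sufficiently large. Let $x$ be a doubly stochastic matrix with zero diagonal whose positive entries lie in $[\exp(-\Delta^a),1/\Delta]$. If its double cover is $\Delta^{-a}$-expanding, then its arcs contain a directed Hamiltonian cycle.*

Put $k=2000$ and $L=10^7$. We write $X\lesssim Y$ if $X\le t^{O(\delta\log(1/\delta))}Y$.

### 6.1. Strands, chords and wires

Start with $t=\Delta^{1/(3000L)}$ and $p=\Delta^{-1/1000}$. Lemma 4.2 gives three classes $A,B,C$ of density $p$. We may assume that every vertex sends weight at least $p/2$ to each class, and receives at least $p/2$ from each.

Take two sparsifications of the link from $A$ to $B$, with disjoint supports and $q=t^{L+1}$. Choose a perfect matching $N$ in the first. Its arcs $s=a_sb_s$ are the *strands*.

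The second sparsification defines a one-sided system on $N$, in which an arc $ss'$ stands for the *chord* $a_sb_{s'}$. Let $G_0$ be a two-sided subsystem of density $1/4$. To *switch* a directed cycle of $G_0$ is to replace its strands by its chords. Every cycle of $G_0$ has even length.

Also sparsify the links from $B$ to $C$, from $C$ to $A$, and from $B$ to $A$, with $q=t^{L+1}$. After contracting the strands, these form a digraph $W_0$ on $N\cup C$. A path of $W_0$ expands to a path of the original digraph, which we call a *wire*.

The following definition is used with increasing values of $t$, always with $\lambda=t^\delta$. A *$t$-pair* consists of two-sided $\lambda^{-1/2}$-expanding systems $G,W$ and measures $\nu_u$ with these properties.

- **(P1)** $G$ is a minor of $G_0$, represented by paths of length at most $t$. Its positive entries are $\Theta(\lambda^{-10^6})$.
- **(P2)** $W$ has sides $U\subseteq N$ and $U'\subseteq C$. Every strand on a path representing an arc of $G$ belongs to $U$.
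- **(P3)** Each $u\in U$ has a probability measure $\nu_u$ on the first side of $G$, and $\sum_u\nu_u(v)\le t^{1/100}$ for every $v$.
- **(P4)** The arcs of $W$, together with the pairs $uv$ with $\nu_u(v)>0$, form a minor of $W_0$. The positive entries of $W$ and of the $\nu_u$ lie in $[t^{-3L},t^{-L}]$.

We count the pairs in (P4) among the arcs of $W$. If $|G|$ and $|W|$ denote the sizes of the sides, then $t^{L-1}\le|G|\le|W|$.

A family of *test measures* is a family of probability measures on the first side of $G$, with atoms at most $t^{-L/2}$. Each support must have size $e^{O(\lambda)}$, and each node must lie in $e^{O(\lambda)}$ supports.

For the initial pair, let $G$ be a sparsification of $G_0$, and let $W$ consist of the two links through $C$. Let $\nu_u$ be the row of the link from $B$ to $A$, conditioned on the first side of $G$. The initial test measures are the rows of $x$ restricted to $A$ and the columns of $x$ restricted to $B$, regarded as measures on $N$ and conditioned on that side. By avoiding local events when choosing $G_0$, we ensure that this conditioning always retains at least an eighth of the mass on $N$.

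### 6.2. Keeping the strands thin

Consider a system or link derived from $G$. Its *load* at a strand is the total weight of its arcs whose paths in $G_0$ contain that strand. We measure the thinness of loads in $W$. Arcs whose paths share an internal strand have a common tail or a common head. Hence the load of $G$ is at most $2$, and is $O(1)$-thin.

Within one level, every system derived from $G$ has at most $t^{k+1}$ neighbours per node and paths of length at most $t^2$. Since $W$ has spread $t^L$, we may impose (S1) in $W$ during every sampling step in $G$. Its error $t^{-L/30}$ is negligible compared with all thinness parameters below. Suppose that the current load is $\beta$-thin. Then the following hold.

- A sparsification has $O(\beta)$-thin load. Its weights are bounded by a constant times the sampled weights, whose means are the old weights.
- A link has $O(\max(p_i,p_j)\beta)$-thin load. Here we bound its weights using Lemma 4.2(2) and the indicators of $C_i\cup Z_i$ and $C_j\cup Z_j$.
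- Boosting with density $p$ gives $O(\lambda^{40}p\beta)$-thin load, provided that we first sparsify all links meeting the media, with $q=\lambda^{20}$.

For the last statement, each of those links has $O(\lambda^{20}mp\beta)$-thin load. An arc of such a link has weight $\Theta(\lambda^{-20})$, and contributes at most $1/m$ after boosting. The central link contributes an $O(p\beta)$-thin load.

Avoiding local events also ensures that a class of density $p$ retains at least a $p/2$ fraction of the current mass of every test measure and every $\nu_u$.

**Lemma 6.2.** *Let $t^{-k}\le\rho\le t^{-1/2}$. Any subsystem of $G$ of constant density, chosen as above, has a minor that is a system with spread $\gtrsim1/\rho$ and $\beta$-thin load, where $\beta\lesssim\rho$. Its first side has mass $\gtrsim\rho$ in every test measure and every $\nu_u$.*

*Proof.* Boost repeatedly. If the current spread is $\Delta'$, the density $\Delta'^{-1/1000}$ increases the spread to at least $\Delta'^{1+1/2000}$. Adjust or omit the last step so that the product of the densities is within a factor $\lambda^{100}$ of $\rho$.

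There are $O(\log(1/\delta))$ steps, and each loses a factor $\lambda^{O(1)}$ in the stated estimates. The size hypothesis of Lemma 5.3 holds throughout because $|G|\ge t^{L-1}$. ∎

### 6.3. Constructing one level

Suppose that we have a $t$-pair with $|W|>t^{10L}$, together with test measures. Put $t'=t^{1+1/(4L)}$. We construct taps, strings and a $t'$-pair.

**Layers and taps.** Take two disjoint subsystems of $G$ of density $1/8$.

Apply Lemma 6.2 to the first, with $\rho=t^{-k}$. Split the result into $t$ disjoint subsystems of density $1/(4t)$, and sparsify each with $q=\lambda^{10^6}$. These are the *layers*. In the first side of each layer, choose a set of *taps* by Lemma 5.4. Avoiding local events, we ensure that
$$\text{the set of all taps has mass at least }t^{-k-1/100}\text{ in every test measure.}\tag{11}$$

Apply Lemma 6.2 to the second subsystem, with $\rho=t^{-1/2}$. Sparsify the result to obtain $G'$, with the entries required by (P1) for $t'$. Path lengths have increased by a factor $\lesssim1$, so (P1) holds.

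Let $E_\ell$ be the set of strands on the paths of layer $\ell$, other than its taps. Let $E'$ be the set of strands on the paths of $G'$. These sets and the set of taps are pairwise disjoint. On each of them, the corresponding load is $\gtrsim1$. Hence $E_\ell$, the set of taps, and $E'$ are thin, with parameters $\lesssim t^{-k-1}$, $\lesssim t^{-k}$ and $\lesssim t^{-1/2}$, respectively.

**Strings.** Apply Lemma 4.2 once to $W$, to obtain the following disjoint classes:

- $A_1,\dots,A_{t+1}\subseteq U$ and $A_1',\dots,A_t'\subseteq U'$, of a common density $p_1$ with $t^{-k-1}\le p_1\lesssim t^{-k-1}$, such that $E_\ell\subseteq A_\ell$ for $\ell\le t$;
- a class containing the taps, which is not used further;
- $H\subseteq U$ and $H'\subseteq U'$, of a common density $p_2$ with $t^{-1/2}\le p_2\lesssim t^{-1/2}$, such that $E'\subseteq H$;
- the $O(1)$ auxiliary classes needed below.

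Avoiding local events, we also ensure that
$$\sum_{u\in A_{t+1}}\nu_u(v)=O(p_1t^{1/100})\quad\text{for every }v.\tag{12}$$
Choose perfect matchings in the links
$$A_1\to A_1'\to A_2\to\dots\to A_t'\to A_{t+1}.$$
They form disjoint paths, the *strings* of this level.

The test measures for the next level are the $\nu_u$ with $u\in A_{t+1}$, conditioned on $G'$. By (12), their sum at any node is at most $t^{-k-0.4}$. Once the next level satisfies (11), we can condition them further on its taps, and their sum at any node is still at most $1$. By Hall's theorem, we can then extend the strings by arcs of $W$ to distinct taps of the next level. We regard that tap as the last arc of the string.

**The next pair.** Boost $H,H'$ to obtain $W'$. Its entries are $O(\lambda^{44}p_2t^{-L})\le t'^{-L}$, and its positive entries are at least $t'^{-3L}$. Property (P2) holds because $E'\subseteq H$. Both new systems have the required expansion because $a\ll\delta$.

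It remains to construct the measures $\nu'_h$. In the proof of Lemma 5.3, each $h\in H$ received $m\gtrsim t^{1/2}$ paths to an auxiliary class, which we now call $B^*$ and take in $U$. Take two more classes $J\subseteq U'$ and $J'\subseteq U$ of the same size as $B^*$, and a medium.

Each $\nu_u$ gives $G'$ mass $\gtrsim t^{-1/2}$. By integrality of flows, we may assign to every $u\in J'$ a node of $G'$ in the support of $\nu_u$, so that each node is assigned $\lesssim t^{1/2+1/100}$ times.

Use Lemma 5.1 to match $J$ to $J'$ by paths. Thus every node of $J$ leads to a node of $G'$. Require that two nodes of $J$ lead to different nodes whenever both are out-neighbours of nodes of $B^*$ reached from the same $h$. This relation has $R\le t^{7L}$, so the lemma applies.

Each arc of the link from $B^*$ to $J$ now extends to a path from some $h\in H$ to some node $v$ of $G'$. No two of these paths have the same pair of ends. Let $\nu'_h(v)$ be the weight of the link arc divided by $m$. These are probability measures satisfying (P4). Their sum at any node is $\lesssim t^{1/100}$, hence at most $t'^{1/100}$. This gives (P3), and the $t'$-pair is complete.

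### 6.4. The last level

Since $t$ increases and $|W|$ decreases, we eventually reach a pair with $|W|\le t^{10L}$.

Apply Lemma 6.2 with $\rho=1/t$. In the resulting system, choose a class of density $\lambda^{-22}$ in the first side, together with a medium, and sparsify the links with $q=\lambda^{20}$. The nodes of this class are the taps of the last level. They satisfy (11).

By Lemma 5.2, the taps lie on disjoint cycles of $G_0$, each containing exactly one tap. The strands on these cycles form a $\beta$-thin set in $W$, with $\beta\lesssim1/t$. Put them in a class of $W$ of density $\lambda^{-22}$, with a medium.

Write each cycle as $s_0s_1\dots s_{2j-1}$, where $s_0$ is its tap. By Lemma 5.2, there is a single wire that avoids all these taps and, for each cycle in turn, visits $s_1,\dots,s_{2j-1}$ in this order. This is the only string of the last level.

Let $\Pi$ consist of the strings of all levels, together with the taps of the first level as paths of one arc. These paths are vertex-disjoint in the original digraph. Indeed, at each level the strings and the paths representing the next level use different classes, and no arc used at a level meets a tap of that level. By downward induction, the arcs used in each $W$ have distinct tails and distinct heads. Disjointness then follows from (P4).

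By (11) for the initial test measures, every vertex sends $x$-weight at least $\beta_0=\Delta^{-1/950}$ to the initial vertices of $\Pi$. It also receives at least this weight from their terminal vertices.

### 6.5. Completing the paths to a cycle factor

We return to the initial values of $t$ and $p$.

**Lemma 6.3.** *There is a cycle factor containing $\Pi$ in which every cycle contains a path of $\Pi$.*

*Proof.* Let $P$ be the set of tails and heads covered by the arcs of $\Pi$. Let $x^\circ$ be the double cover with $P$ deleted. The vertices of $P$ are copies of nodes in the $O(p)$-thin set $A\cup B\cup C$.

Extend any function $f$ from $x^\circ$ to $P$ by averaging over neighbours outside $P$. The edges meeting $P$ contribute at most $2\sum_{v\in P}\operatorname{osc}_vf=O(p)\|f\|_x$ to $\|f\|_x$. Hence $\|f\|_x\le2\|f\|_{x^\circ}$, so $x^\circ$ inherits the expansion of $x$ up to a constant factor.

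With all target degrees equal to $1$, the expression inside the absolute value in (1) is
$$\sum_{u,w\in P}x(uw)\nabla f(uw)-\sum_{e\in\Pi}\nabla f(e).$$
The first sum is $O(p)\|f\|_x$. In the second, replacing $f$ by $\bar f$ costs $O(p)\|f\|_x$. The arcs of $\Pi$ lie in sparsified links, so Lemmas 3.3 and 4.2(4) give
$$\sum_{e\in\Pi}|\nabla\bar f(e)|=O(t^{L+1}p)\|f\|_x=o(\|f\|_x).$$
Thus $x^\circ$ can be reweighted to a doubly stochastic matrix $x'$.

Contract each path of $\Pi$ to a node, called a *root*, and call the other nodes *ordinary*. Then $x'$ is a matrix on these nodes, with loops only at roots. The roots satisfy the first two conditions of (3) with parameter $O(p)\le\eta$. The weights $\rho^+(u)$ from $u$ to the roots and $\rho^-(u)$ from the roots to $u$ are at least $\beta_0/2$.

Put $K=\lceil10/\beta_0\rceil$, and give the ordinary nodes independent uniform labels $\chi(u)\in\{1,\dots,K\}$. Let $z=x'\phi$, where
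$$\phi(u,w)=\begin{cases}
\frac{K^2}{K-1}\,1_{\chi(w)=\chi(u)+1}&\text{if $u,w$ are ordinary},\\[2pt]
\big(1-\frac K{K-1}(1-\rho^+(u))1_{\chi(u)<K}\big)/\rho^+(u)&\text{if only $w$ is a root},\\[2pt]
\big(1-\frac K{K-1}(1-\rho^-(w))1_{\chi(w)>1}\big)/\rho^-(w)&\text{if only $u$ is a root},\\[2pt]
1&\text{if both are roots.}
\end{cases}$$
We have $\mathbb E\phi=1$ and $0\le\phi\le2K$, with $\phi\ge1/2$ on arcs meeting a root. Each degree has mean $1$, even after conditioning on the label of its node.

Choose the labels so that all degrees are $1\pm\varepsilon$, where $\varepsilon=O(\Delta^{-1/30})$. Also require (S2) for $\phi$, and Lemma 4.1 for the labels $1$ and $2$.

Given $f$, that lemma provides $h$ such that both $\|h\|$ and the sum of $|f-\bar h|$ over tails labelled $1$ and heads labelled $2$ are $O(K)\|f\|_z$. In particular, $\|\bar h\|_z=O(K^2)\|f\|_z$. Every copy of a root has $z$-weight $\Omega(1/K)$ towards those tails and heads. Every other vertex has $z$-weight $\Omega(1/K)$ towards the roots. Two applications of the triangle inequality give
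$$\sum|f-\bar h|=O(K^4)\|f\|_z .$$
The left side of (1), with target degrees $1$, is therefore at most
$$\varepsilon\sum|f-\bar h|+\Big|\sum(x'-z)\nabla\bar h\Big|=O(\varepsilon K^4)\|f\|_z\le\tfrac12\|f\|_z .$$

So the support of $z$ carries a doubly stochastic matrix, and hence contains a perfect matching. Labels increase along arcs between ordinary nodes. Every cycle of the corresponding factor therefore contains a root. ∎

### 6.6. Putting everything together

*Proof of Theorem 6.1.* Start with the factor of Lemma 6.3, and process the levels in order. We maintain the following invariant before processing level $j$:

> All strings of level at least $j$ are intact. Every cycle contains either such a string or a tap of level $j$ belonging to $\Pi$.

This holds for $j=1$. For each cycle containing no string of level at least $j$, choose one such tap on it.

Suppose that $j$ is not the last level. In each layer, Lemma 5.4 gives disjoint cycles that cover the chosen taps and avoid all other taps. They lift to disjoint cycles of $G_0$, all of whose strands lie in the current factor. Switch them all.

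Follow the new factor from $a_s$, where $s\in A_\ell$. The next vertex is $b_{s'}$, where $s'$ is either in $A_\ell$ or a chosen tap of layer $\ell$. In the second case, we traverse the old cycle of $s'$, which has no other changed arc, and arrive at $a_{s'}$. All taps lie in one side of the layer, so the next chord leads to $b_{s''}$ with $s''\in A_\ell$.

In either case, an unchanged wire then leads to $A_{\ell+1}$. Thus every cycle containing a new arc reaches the end of a string, which is a tap of level $j+1$. Every other cycle is unchanged and contains a string of level at least $j$. The strings of higher levels are untouched, so the invariant holds for $j+1$.

At the last level, switch the cycle $s_0s_1\dots s_{2j-1}$ of each chosen tap $s_0$. Write $s_i=a_ib_i$. The relevant part of the last string becomes
$$a_1\to b_2\rightsquigarrow a_3\to b_4\rightsquigarrow\dots\rightsquigarrow a_{2j-1}\to b_0\rightsquigarrow a_0\to b_1\rightsquigarrow a_2\to b_3\rightsquigarrow\dots\to b_{2j-1}.$$
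Here $b_0\rightsquigarrow a_0$ is the old cycle of the tap, and the other wavy arrows are wires. The new path has the same ends as the old one. It covers all the old vertices together with the cycle of the tap. Hence every remaining cycle is inserted into the cycle of the last string, which becomes Hamiltonian. ∎

*Proof of Theorems 1.2 and 1.3.* Take $c=a/2$. For Theorem 1.2, apply Theorem 6.1 to the adjacency matrix divided by $d$.

For Theorem 1.3, give each edge weight $1/d$. Take two sparsifications with disjoint supports, using $q=d/2$ and $t=d$. Contract a perfect matching of the first. The second then defines a doubly stochastic matrix with zero diagonal, to which Theorem 6.1 applies with $\Delta=\Theta(d)$. Expanding the matching edges turns its Hamiltonian cycle into one of the original graph. ∎

## 7. Hamiltonian Cycles in Vertex-Transitive Digraphs

We use two results of Tessera and Tointon [12].

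**(TT1)** For every $A$ there are $r_0$ and $C$ with the following property. If a connected vertex-transitive graph has a ball of some radius $\rho\ge r_0$ with at most $\rho^A$ vertices, then its balls of every radius $R\ge\rho$ have at most $R^C$ vertices.

**(TT2)** Fix $c>0$. Let $\Gamma$ be a sufficiently large finite connected graph of diameter at least $|\Gamma|^c$, and let $G\le\operatorname{Aut}\Gamma$ be transitive. Then $G$ has an intransitive normal subgroup $H$ such that $G/H$ has a nilpotent subgroup of index bounded in terms of $c$.

The averaging below is that of Coulhon and Saloff-Coste [11], used here to choose edge weights.

*Proof of Theorem 1.4.* Let $d$ be the degree of $D$. Let $\Gamma$ be the vertex-transitive graph on $V(D)$ in which two vertices are adjacent if they have a common out-neighbour.

For (1), put $A=4/a$ and choose $c$ small in terms of $A$. By (TT1), balls of radius $\rho\ge r_0$ in $\Gamma$ have at least $\min\{\rho^A,n\}$ vertices. Otherwise we would have $n\le\operatorname{diam}(\Gamma)^C\le n^{cC}$. Consequently, for $d/2\le s\le n$, all balls of some radius $O(s^{1/A})$ in $B(D)$ have at least $2s$ vertices.

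For each vertex $v$ of $B(D)$, choose a uniform vertex of its ball of radius $\rho$, and then a uniform geodesic to that vertex. Weight each edge by its expected total use. These weights are invariant under automorphisms of $D$, so all degrees are equal, and they are at most $2\rho$. Normalising gives a doubly stochastic matrix $x_\rho$.

If all balls of radius $\rho$ have at least $2|S|$ vertices, then each geodesic starting in $S$ ends outside $S$ with probability at least $1/2$. Hence
$$x_\rho(\partial S)\ge\frac{|S|}{4\rho}.$$

Let $x_0$ be the adjacency matrix divided by $d$, and put
$$x=(1-d^{-a/2})\,x_0+d^{-a/2}\sum_{j\ge1}\frac{x_{2^j}}{j(j+1)} .$$
Its positive entries lie in $[1/(2d),\,2d^{-a/2}]$. If $|S|\le d/2$, the first term gives $x(\partial S)\ge|S|/4$. If $d/2<|S|\le n$, the second term gives
$$x(\partial S)=\Omega\Big(\frac{d^{-a/2}|S|^{1-a/4}}{\log^2|S|}\Big)\ge|S|^{1-a},$$
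since $d$ is large. Theorem 6.1 therefore applies with $\Delta=d^{a/2}/2$.

For (2), the components of $\Gamma$ form an invariant partition, and they are not single vertices. So $\Gamma$ and $B(D)$ are connected. If (1) does not apply, then $\operatorname{diam}\Gamma\ge n^{c/2}$, and we apply (TT2) to $G=\operatorname{Aut}D$.

Primitivity forces $H=1$. Since $n$ is large, $G$ has a nontrivial nilpotent normal subgroup, and hence a nontrivial elementary abelian normal subgroup. By primitivity, this subgroup acts regularly. Thus $D$ is a connected Cayley digraph of prime-power order. Every such digraph is Hamiltonian by a theorem of Witte [14]. ∎
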